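\documentclass[11pt,leqno]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}

\begin{center}
{\bf ESCAPING ORBITS OF OUTER BILLIARDS AROUND STRICTLY CONVEX
TABLES}\footnote{MSC: 37C83, 37E40, 37J40, 37E10

Keywords and phrases: outer billiard, Moser--Neumann problem, break point,
total jump, invariant curve}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Let $K$ be a strictly convex planar body whose radius of curvature $\rho$ is a
piecewise $C^1$ function of the normal direction, and let $w$ be the width of
$K$. Denote by $\sigma_K$ the sum of the jumps of $\rho w^3$. We prove that if
$\sigma_K\neq0$, then the outer billiard around $K$ has no invariant curves far
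from $K$ and has orbits tending to infinity. This applies whenever $\rho$ has
exactly one jump. We also prove that a generic $C^2$ oval of positive curvature
has no invariant curves at all and has orbits tending to infinity. Thus the
Moser--Neumann question on unbounded orbits has a positive answer for strictly
convex tables, even of class $C^2$.
\end{abstract}

\section{Introduction}

Let $K\subset\R^2$ be a compact convex set with interior points. From a point
$z$ outside $K$ draw the supporting ray which has $K$ on its left, and reflect
$z$ in the point of contact. The resulting map $T$ is the \textbf{outer
billiard} around $K$. It goes back to B.~H.~Neumann \cite{Ne}, and J.~Moser
\cite{Mo1,Mo2} proposed it as a model for the stability of planetary motion.
The Moser--Neumann problem asks whether $T$ can have unbounded orbits.

For sufficiently smooth ovals KAM theory gives invariant curves arbitrarily far
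from $K$. The following theorem was outlined by Moser and proved by R.~Douady
\cite{Do}.

\begin{theorem}
If $\partial K$ is a $C^6$ curve of positive curvature, then all orbits of $T$
are bounded.
\end{theorem}

The orbits are also bounded for quasi-rational polygons \cite{VS,Ko,GS}.
Unbounded orbits were found by R.~Schwartz \cite{S1,S2} and by D.~Dolgopyat and
B.~Fayad \cite{DF}, who proved the first and the second part, respectively, of

\begin{theorem}
The outer billiard has unbounded orbits if $K$ is an irrational kite or a
half-disc.
\end{theorem}

In these examples $\partial K$ contains a segment and $T$ is discontinuous. To
our knowledge, no strictly convex table with an unbounded orbit has been known.
For such a table $T$ is an area-preserving twist homeomorphism. One has to rule
out all distant invariant curves, although $T$ is closer and closer to an
integrable map at infinity. The known non-existence results concern the other
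end of the phase space. Adapting a theorem of A.~Hubacher \cite{Hu} on inner
billiards, P.~Boyland \cite{Bo} obtained

\begin{theorem}
If the radius of curvature of $\partial K$ vanishes or has a jump at some
point, then there are no invariant curves near $\partial K$.
\end{theorem}

F.~Takens \cite{Ta} and M.~Herman \cite{He} destroyed invariant curves of an
integrable twist map by specially designed perturbations of low smoothness. A
jump of the derivative does not by itself destroy all of them: S.~Bullett
\cite{Bu} found many invariant curves for the piecewise linear standard map.

We now describe our tables. For $x\in S^1=\R/2\pi\Z$ put $n(x)=(\cos x,\sin x)$
and $t(x)=(-\sin x,\cos x)$, and let $p(x)=\max_{z\in K}\langle z,n(x)\rangle$
be the support function. We call $K$ a \textbf{table} if $p\in C^1$ and $p'$ is
Lipschitz. A table is strictly convex. Its point of contact, radius of curvature
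and width in the direction $x$ are
$$
\gamma=p\,n+p'\,t,\qquad \rho=p+p''\geq0,\qquad w(x)=p(x)+p(x+\pi).
$$
Corners are allowed; they correspond to intervals on which $\rho=0$. The map $T$
sends $\gamma(x)-rt(x)$ to $\gamma(x)+rt(x)$ for $r>0$.

\begin{definition}
A table $K$ is a \textbf{$P$-table} if there is a finite set $B(K)\subset S^1$
of \textbf{break points} such that $\rho$ extends to a $C^1$ function on the
closure of each complementary arc. Its \textbf{total jump} is
$$
\sigma_K=\sum_{b\in B(K)}\big(\rho(b+0)-\rho(b-0)\big)\,w(b)^3 .
$$
\end{definition}

\begin{definition}
An \textbf{invariant curve} is a continuous function $\psi:S^1\to(0,\infty)$
such that the closed curves $\Gamma^{\pm}=\gamma\pm\psi t$ have the same image.
\end{definition}

This common image surrounds $K$ and is preserved by $T$. We prove the following
two theorems.

\begin{theorem}\label{A}
Let $K$ be a $P$-table with $\sigma_K\neq0$. Then there is $R_0>0$ such that
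\begin{enumerate}
\item[(1)] there is no invariant curve with $\min\psi\geq R_0$;
\item[(2)] for every $R\geq R_0$ there is a point $z=\gamma(x)+Rt(x)$ with
$|T^kz|\to\infty$ as $k\to+\infty$.
\end{enumerate}
\end{theorem}

The hypothesis holds whenever $\rho$ has exactly one jump. An explicit example
is
$$
p(x)=1+\varepsilon x(1+\cos x),\qquad |x|\leq\pi,\qquad 0<|\varepsilon|<1/\pi,
$$
for which $\rho=1+\varepsilon(x-2\sin x)$. Its boundary is a $C^1$ curve of
positive curvature, analytic except at one point, and as close to a circle as we
wish.

The $C^2$ ovals of positive curvature are described by the open subset
$\mathcal O=\{p: p+p''>0\}$ of $C^2(S^1)$.

\begin{theorem}\label{B}
There is a dense $G_\delta$ subset of $\mathcal O$ whose tables have no
invariant curves. For each of these tables and every $R>0$ there is a point
$z=\gamma(x)+Rt(x)$ with $|T^kz|\to\infty$ as $k\to+\infty$.
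\end{theorem}

Theorem \ref{A} says nothing about tables with $\sigma_K=0$, which include all
$P$-tables with an axis of symmetry. The exact smoothness between $C^2$ and
$C^6$ at which unbounded orbits disappear is also not determined here.

The plan of the proof comes from A.~Dzhalilov, D.~Mayer and U.~Safarov
\cite{DMS}, who showed that a conjugacy between circle maps with different total
jumps is singular. They compare two estimates of a cross-ratio distortion. At a
point where the conjugacy has a positive derivative, the distortion is
negligible. Computed along orbits, with the preimages of all break points under
control, it has a definite size, because the total jumps differ. Here an
invariant curve takes the place of the conjugacy, and the area between an arc
and its chord takes the place of the cross-ratio. We cut the curve along the
orbits of the break points instead of covering them. The total jump then enters
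as the integral of a derivative, as in von Neumann's work on special flows
\cite{vN}.

\section{Preliminaries and Notations}

Let $K$ be a table with inradius $d_0$ and diameter $d_1$, and let
$\Omega=\R^2\setminus K$. We write $\|\cdot\|$ for the supremum norm, $|I|$ for
the length of an arc, and $u\times v$ for the determinant of two vectors. Thus
$t(x)\times t(y)=\sin(y-x)$. Note that $\gamma'=\rho\,t$.

Each of the maps $(x,r)\mapsto\gamma(x)\pm rt(x)$ is a homeomorphism of
$S^1\times(0,\infty)$ onto $\Omega$, with Jacobian of modulus $r$. Hence $T$ is
an area-preserving homeomorphism of $\Omega$. We use the map with the plus sign
to define coordinates $(x,r)$ on $\Omega$, and we lift $x$ to $\R$ when
convenient.

If $0<\Delta:=y-x<\pi$, the supporting lines with normals $n(x)$ and $n(y)$ meet
at the point
$$
z(x,y)=\gamma(x)+r^+(x,y)\,t(x)=\gamma(y)-r^-(x,y)\,t(y),
$$
where
\begin{equation}\label{rpm}
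r^+=\int_x^y\rho(s)\frac{\sin(y-s)}{\sin\Delta}\,ds,\qquad
r^-=\int_x^y\rho(s)\frac{\sin(s-x)}{\sin\Delta}\,ds .
\end{equation}
The numbers $r^\pm$ vanish together, and this happens exactly when
$z(x,y)\in K$. Otherwise $T(x,r^+)=(y,r^-)$. Differentiation gives
\begin{equation}\label{der}
\begin{aligned}
\partial_xr^+&=-\rho(x)+r^+\cot\Delta,&\qquad \partial_yr^+&=r^-/\sin\Delta,\\
\partial_yr^-&=\rho(y)-r^-\cot\Delta,&\qquad \partial_xr^-&=-r^+/\sin\Delta .
\end{aligned}
\end{equation}
So $r^+(x,\cdot)$ increases from $0$ to $\infty$ and $r^-(\cdot,y)$ decreases
from $\infty$ to $0$, in both cases strictly where positive. For $r>0$ let
$\Phi(x,r)$ be the solution $y$ of $r^+(x,y)=r$. It is continuous, and strictly
increasing in $r$.

The body $K$ is seen from $z(x,y)\in\Omega$ under the angle
$\delta:=\pi-\Delta$. Considering the inscribed disc, formula (\ref{rpm}) and
the triangle inequality, we get
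\begin{equation}\label{ang}
\delta\geq\frac{2d_0}{r^\pm+d_1},\qquad
r^\pm\leq\|\rho\|\tan\frac\Delta2\leq\frac{2\|\rho\|}{\delta},\qquad
|r^+-r^-|\leq d_1 .
\end{equation}
Since $\int_x^{x+\pi}\rho(s)\sin(s-x)\,ds=w(x)$, formula (\ref{rpm}) also gives
\begin{equation}\label{width}
r^+\sin\delta=w(x)+O(\delta).
\end{equation}

For an invariant curve $\psi$ put $f(x)=\Phi(x,\psi(x))$. Then
$\Gamma^+=\Gamma^-\circ f$. Hence $f$ is the lift of an orientation preserving
circle homeomorphism, which we denote by the same letter, and
\begin{equation}\label{inv}
\psi(x)=r^+(x,f(x))=r^-(f^{-1}(x),x).
\end{equation}
The next lemma is Birkhoff's Lipschitz estimate in our setting.

\begin{lemma}\label{lip}
Let $\psi$ be a function on $S^1$ with $0<a\leq\psi\leq b$. Suppose that
$\psi(x)=r^+(x,f(x))=r^-(g(x),x)$ for some nondecreasing functions $f$ and $g$.
Then $\psi$ is Lipschitz, with a constant depending only on $b$, a lower bound
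for $d_0$, and upper bounds for $d_1$ and $\|\rho\|$.
\end{lemma}

\textbf{Proof of Lemma \ref{lip}.} By (\ref{ang}), the numbers $f(x)-x$ and
$x-g(x)$ lie in an interval $[\Delta_0,\pi-\delta_0]$, where $\Delta_0>0$ and
$\delta_0=2d_0/(b+d_1)$. For $\Delta\leq\pi-\delta_0$, the derivatives
$\partial_xr^+$ and $\partial_yr^-$ are bounded in modulus by
$\Lambda=\|\rho\|\big(1+(1-\cos\delta_0)^{-1}\big)$. If $x<x'<x+\Delta_0$, then
monotonicity gives
$$
\psi(x')\geq r^+(x',f(x))\geq\psi(x)-\Lambda(x'-x),
$$
$$
\psi(x)\geq r^-(g(x'),x)\geq\psi(x')-\Lambda(x'-x).
$$
This proves the lemma. \qed

\medskip
In particular every invariant curve is Lipschitz. By (\ref{der}) and
(\ref{inv}), so are the maps $f$ and $f^{-1}$.

\begin{lemma}\label{closed}
Let $p_j$ and $p$ be support functions of tables, with $p_j\to p$ in $C^1$ and
$\sup_j\|p_j+p_j''\|<\infty$. If every $p_j$ has an invariant curve with values
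in $[1/R,R]$, then so does $p$.
\end{lemma}

\textbf{Proof of Lemma \ref{closed}.} By Lemma \ref{lip} these curves are
uniformly Lipschitz, so a subsequence converges uniformly. The corresponding
curves $\Gamma_j^\pm$ converge uniformly too, and the equality of their images
passes to the limit. \qed

\section{On the area distortion of invariant curves}

\begin{definition}
Let $\Gamma:S^1\to\R^2$ be Lipschitz. The \textbf{area distortion} of $\Gamma$
on an arc $I=[x,x']$ is the signed area between $\Gamma(I)$ and its chord:
$$
A(I;\Gamma)=\frac12\int_x^{x'}\big(\Gamma(s)-\Gamma(x)\big)\times\Gamma'(s)\,ds .
$$
\end{definition}

We first compute how this quantity changes under one step of the billiard. At a
break point, $\rho$ and $\rho'$ denote the limits from the right.

\begin{lemma}\label{step}
Let $\psi$ be an invariant curve of a $P$-table and put $A(I)=A(I;\Gamma^-)$. If
$I=[x,x+\ell]$ has no break point in its interior, then
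\begin{equation}\label{bend}
A(f(I))-A(I)=\frac{\ell^3}{6}\Big(3\rho(x)\frac{\psi(x+\ell)-\psi(x)}{\ell}
-\psi(x)\rho'(x)+o(1)\Big)
\end{equation}
as $\ell\to0$, uniformly in $x$.
\end{lemma}

\textbf{Proof of Lemma \ref{step}.} Since $\Gamma^+=\Gamma^-\circ f$, we have
$A(f(I))=A(I;\Gamma^+)$. Put $x'=x+\ell$, $u(s)=\gamma(s)-\gamma(x)$ and
$v(s)=\psi(s)t(s)-\psi(x)t(x)$. Then
$$
A(I;\Gamma^+)-A(I;\Gamma^-)=\int_I(u\times v'+v\times u')\,ds
=u(x')\times v(x')+2\int_Iv\times u'\,ds .
$$
As $u'$ is parallel to $t$, the last integral equals
$u(x')\times\psi(x)t(x)$. Therefore
\begin{align*}
A(f(I))-A(I)&=u(x')\times\big(\psi(x')t(x')+\psi(x)t(x)\big)\\
&=\big(\psi(x')-\psi(x)\big)\int_0^\ell\rho(x+s)\sin(\ell-s)\,ds\\
&\qquad+\psi(x)\int_0^\ell\rho(x+s)\big(\sin(\ell-s)-\sin s\big)\,ds .
\end{align*}
The first integral is $\rho(x)\ell^2/2+O(\ell^3)$, and $\psi$ is Lipschitz. In
the second integral substitute $\rho(x+s)=\rho(x)+\rho'(x)s+o(\ell)$. The
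constant term contributes zero, and $\int_0^\ell s(\ell-2s)\,ds=-\ell^3/6$. This
gives (\ref{bend}). \qed

\medskip
Both main theorems rest on the following result. It says that the area
distortion cannot drift in one direction, even if finitely many exceptional
points are allowed. No assumption is made on the rotation number.

\begin{theorem}\label{core}
Let $\Gamma:S^1\to\R^2$ be Lipschitz and put $A(I)=A(I;\Gamma)$. Let $h$ be an
orientation preserving Lipschitz homeomorphism of $S^1$, and let
$\Sigma\subset S^1$ be finite. Then there are no constants $c,\ell_0>0$ and no
sign such that
\begin{equation}\label{drift}
\pm\big(A(h(I))-A(I)\big)\geq c\,|I|^3
\end{equation}
for all arcs $I$ of length less than $\ell_0$ whose interior misses $\Sigma$.
\end{theorem}

\textbf{Proof of Theorem \ref{core}.} Suppose that (\ref{drift}) holds.
Reflecting $\Gamma$ if necessary, we take the plus sign. We may assume that
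$\Sigma$ has $m\geq1$ points. Call an arc \emph{admissible} if it is shorter
than $\ell_0$ and its interior misses $\Sigma$.

\emph{Step 1: $h$ is minimal.} Otherwise, by Poincar\'e's classification, either
some iterate $h^q$ is the identity, or there is an open arc $J$ with pairwise
disjoint images $h^k(J)$, $k\in\Z$. In the first case choose an arc $I$ whose
$q$ images are admissible. Summing (\ref{drift}) over them gives $0>0$.

In the second case $|h^k(J)|\to0$ as $|k|\to\infty$, and each point of $\Sigma$
lies in at most one image of $J$. So $J$ contains an arc $I$ all of whose images
are admissible. The sequence $A(h^k(I))$, $k\in\Z$, is then strictly increasing
and tends to $0$ at both ends. This is impossible.

\emph{Step 2: the distortion of a fine partition is small.} Let $\Lambda$ be a
Lipschitz constant of $\Gamma$, and let $e_I$ be the mean of $\Gamma'$ over
$I=[x,x']$. Write $\Gamma(s)-\Gamma(x)=(s-x)e_I+q(s)$ and
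$\theta=\int_I|q'|\,ds$. Then $|q|\leq\theta\leq2\Lambda|I|$, and
\begin{align*}
|A(I)|&=\frac12\Big|\int_I\big((s-x)e_I\times q'+q\times e_I+q\times q'\big)\,ds\Big|\\
&\leq2\Lambda|I|\,\theta\leq2\Lambda|I|^{3/2}\|\Gamma'-e_I\|_{L^2(I)} .
\end{align*}
For a partition $\mathcal P$ of $S^1$ into arcs put
$$
D(\mathcal P)=\sum_{I\in\mathcal P}A(I),\qquad
C(\mathcal P)=\sum_{I\in\mathcal P}|I|^3 .
$$
Let $e_{\mathcal P}$ be the function equal to $e_I$ on each $I\in\mathcal P$.
The Cauchy--Schwarz inequality gives
\begin{equation}\label{small}
|D(\mathcal P)|\leq2\Lambda\,\|\Gamma'-e_{\mathcal P}\|_{L^2}\,C(\mathcal P)^{1/2}.
\end{equation}
The $L^2$ norm here tends to $0$ with the mesh of $\mathcal P$, as one sees by
approximating $\Gamma'$ in $L^2$ by continuous functions.

\emph{Step 3: cutting along the orbits of $\Sigma$.} Fix a large $N$. For
$0\leq k\leq N$ let $\mathcal P_k$ be the partition by the points of the sets
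$h^j(\Sigma)$, $k-N\leq j\leq k$. Write $D_k=D(\mathcal P_k)$ and
$C_k=C(\mathcal P_k)$.

The range of $j$ contains $[0,N/2]$ or $[-N/2,0]$. By Step 1, the mesh of
$\mathcal P_k$ therefore tends to $0$ as $N\to\infty$, uniformly in $k$. The
range also contains $j=0$, so all arcs of $\mathcal P_k$ are admissible for
large $N$. Since $h(\mathcal P_k)=\mathcal P_{k+1}$, we obtain
\begin{equation}\label{incr}
D_{k+1}-D_k\geq c\,C_k,\qquad 0\leq k<N .
\end{equation}
Put $E=1/(m(N+1))$. The partition $\mathcal P_k$ has at most $1/E$ arcs, so
$C_k\geq E^2$ by H\"older's inequality. As $h$ is Lipschitz,
$C_{k+1}\leq\mathrm{const}\cdot C_k$. Hence (\ref{small}) yields positive
numbers $\eta=\eta(N)\to0$ such that
$$
\max\{|D_k|,|D_{k+1}|\}\leq\eta\,C_k^{1/2},\qquad 0\leq k<N .
$$

Let $\tau_k=D_k/(\eta E)$. Every $\tau$ between $\tau_k$ and $\tau_{k+1}$
satisfies $1+\tau^2\leq2C_k/E^2$. By (\ref{incr}) and the mean value theorem,
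$$
\arctan\tau_{k+1}-\arctan\tau_k\geq\frac{c\,C_k}{\eta E}\cdot\frac{E^2}{2C_k}
=\frac{cE}{2\eta}.
$$
Summing over $0\leq k<N$, we get $\pi\geq cNE/(2\eta)\geq c/(4m\eta)$. This is
false for large $N$, and the theorem is proved. \qed

\section{Escaping orbits of tables without invariant curves}

For twist diffeomorphisms it is known from the work of Birkhoff (see \cite{He}),
Le Calvez \cite{LC} and Mather \cite{Ma} that orbits cross a region free of
invariant curves. Our map need not be differentiable, and its twist degenerates
at infinity, so we prove the version that we need. The construction is modelled
on the trimming of graphs used by Katznelson and Ornstein \cite{KO}.

\begin{theorem}\label{esc}
Let $K$ be a table and $R>0$. If there is no invariant curve with $\psi\geq R$,
then there is a point $z=\gamma(x)+Rt(x)$ with $|T^kz|\to\infty$ as
$k\to+\infty$.
\end{theorem}

\textbf{Proof of Theorem \ref{esc}.} \emph{Step 1: a sequence of graphs.} We
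construct functions $\psi_k$ on $S^1$, each of them left-continuous, upper
semicontinuous, and bounded away from $0$ and $\infty$. Start with
$\psi_0\equiv R$. Given $\psi_k$, put
\begin{gather*}
f_k(x)=\Phi(x,\psi_k(x)),\qquad g_k(y)=\min\{x\in\R: f_k(x)\geq y\},\\
\psi_{k+1}(y)=r^-(g_k(y),y).
\end{gather*}
The function $f_k$ is upper semicontinuous and left-continuous, and $f_k(x)-x$
lies in a compact subset of $(0,\pi)$. Hence the minimum exists, and
$f_k(g_k(y))=y$. It follows that
\begin{equation}\label{back}
T\big(g_k(y),\psi_k(g_k(y))\big)=\big(y,\psi_{k+1}(y)\big).
\end{equation}
In particular $\psi_{k+1}$ is bounded away from $0$ and $\infty$.

The function $g_k$ is nondecreasing and commutes with translation by $2\pi$. It
is left-continuous, because $f_k$ is upper semicontinuous. Since $r^-$ is
nonincreasing in its first argument, $\psi_{k+1}$ is left-continuous and upper
semicontinuous. This completes the construction.

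Let $Q_k=\{(x,r):0<r\leq\psi_k(x)\}$. If $z(x,y)\in Q_k$, then $y\leq f_k(x)$.
Hence $x\geq g_k(y)$ and $r^-(x,y)\leq\psi_{k+1}(y)$. Thus
\begin{equation}\label{incl}
T(Q_k)\subset Q_{k+1},
\end{equation}
and the area of $Q_k$ is nondecreasing in $k$.

\emph{Step 2: the functions $\psi_k$ are not uniformly bounded.} Suppose that
they are, and let $Q$ be the closure of $\bigcup_kQ_k$ in $\Omega$. By
(\ref{incl}), $Q\subset T^{-1}(Q)$, and these two closed sets have the same
finite area. The open set $\operatorname{int}T^{-1}(Q)\setminus Q$ has area
zero, so it is empty. Hence $U=\operatorname{int}Q$ satisfies $T^{-1}(U)=U$.

Like $Q$, the set $U$ is the region under a graph: $U=\{0<r<\psi(x)\}$ for a
bounded function $\psi\geq R$. Define $f$ and $g$ by
$\psi(x)=r^+(x,f(x))=r^-(g(x),x)$. The invariance of $U$ means that
$r^+(x,y)<\psi(x)$ if and only if $r^-(x,y)<\psi(y)$. In other words,
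\begin{equation}\label{equiv}
y<f(x)\iff g(y)<x\qquad\text{whenever }0<y-x<\pi .
\end{equation}
If we had $x<x'$ and $f(x')<y<f(x)$, then (\ref{equiv}) would give $g(y)<x<x'$
and so $y<f(x')$, which is absurd. Therefore $f$ is nondecreasing, and in the
same way so is $g$.

By Lemma \ref{lip}, $\psi$ is continuous. The boundaries of $U$ and $T^{-1}(U)$
in $\Omega$ are then the images of $\Gamma^+$ and $\Gamma^-$. So $\psi$ is an
invariant curve, contrary to the hypothesis.

\emph{Step 3: a graph which is high somewhere is high everywhere.} We claim that
for every $b>0$ there are $N$ and $b'$ with the following property: for
$k\geq N$, the function $\psi_k$ cannot take both a value $\leq b$ and a value
$\geq b'$.

Let $\psi_k(y_0)\leq b$ and $\psi_k(y_0')\geq b'$, where
$y_0\leq y_0'\leq y_0+2\pi$. For $1\leq j\leq N$ put $y_j=g_{k-j}(y_{j-1})$ and
$\delta_j=\pi-(y_{j-1}-y_j)$, and define $y_j'$, $\delta_j'$ similarly. By
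monotonicity $y_N\leq y_N'\leq y_N+2\pi$, so $\sum\delta_j$ and $\sum\delta_j'$
differ by at most $2\pi$. By (\ref{back}) both sequences describe backward
orbits of $T$. Hence (\ref{ang}) gives, for $b'>Nd_1$,
$$
\sum_{j=1}^N\delta_j\geq\sum_{j=1}^N\frac{2d_0}{b+(j+1)d_1},\qquad
\sum_{j=1}^N\delta_j'\leq\frac{2N\|\rho\|}{b'-Nd_1}.
$$
Choose $N$ so that the first bound exceeds $3\pi$, and then $b'$ so that the
second is less than $\pi$. This proves the claim.

\emph{Step 4: the orbit.} By Steps 2 and 3, $\inf\psi_k\to\infty$ along a
subsequence. The areas of the sets $Q_k$ are nondecreasing, so they tend to
infinity. Hence $\sup\psi_k\to\infty$ along the whole sequence, and
$\inf\psi_k\to\infty$ by Step 3.

By (\ref{back}), for each $k$ there is a point $z_k$ with $r$-coordinate $R$
such that $T^jz_k$ lies on the graph of $\psi_j$ for all $j\leq k$. Let $z$ be a
limit point of the sequence $z_k$. By continuity the $r$-coordinate of $T^jz$ is
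at least $\inf\psi_j$ for every $j$. Hence $|T^jz|\to\infty$. \qed

\section{Proof of Theorem \ref{A}}

Fix a $P$-table $K$. We study an invariant curve $\psi$ for which $\min\psi$ is
large. Until further notice $o(1)$ denotes a quantity which tends to $0$ as
$\min\psi\to\infty$, uniformly in the curve and in the point on it.

For $x\in\R$ and $k\in\Z$ put
$$
x_k=f^k(x),\qquad s_k=k\pi-x_k,\qquad \delta_k=s_{k+1}-s_k=\pi-(x_{k+1}-x_k).
$$
On a given curve the numbers $\delta_k$ are bounded away from $0$, so
$s_k\to\pm\infty$ as $k\to\pm\infty$. The width is $\pi$-periodic, so
$w(x_k)=W(s_k)$ with $W(s):=w(-s)$. By (\ref{ang}) and (\ref{width}),
\begin{equation}\label{del}
\delta_k=o(1),\qquad \psi(x_k)\delta_k=(1+o(1))\,w(x_k),\qquad
\delta_{k+1}=(1+o(1))\,\delta_k .
\end{equation}

Modulo $2\pi$, the point $x_k$ equals $-s_k$ for even $k$ and $\pi-s_k$ for odd
$k$. Also $\delta_k=(\frac12+o(1))(s_{k+2}-s_k)$. Thus the terms of each parity
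in the following sum form a Riemann sum. For every piecewise continuous function
$G$ on $S^1$ and every fixed $S>0$ we obtain
\begin{equation}\label{riem}
\sum_{i\leq k<j}\delta_kG(x_k)
=\frac12\int_{s_i}^{s_j}\big(G(-s)+G(\pi-s)\big)\,ds+o(1),
\end{equation}
provided that $0\leq s_j-s_i\leq S$.

The next lemma determines the slope of a distant invariant curve. Its proof uses
positive Jacobi fields in the manner of E.~Hopf \cite{Ho}.

\begin{lemma}\label{far}
Fix $S>0$. For almost every $x$ and all $k\geq0$ with $s_k-s_0\leq S$,
\begin{equation}\label{slope}
\frac{\psi'(x)}{\psi(x)}=-\frac{w'(x)}{w(x)}+o(1),\qquad
Df^k(x)=(1+o(1))\,\frac{w(x_k)^2}{w(x)^2}.
\end{equation}
\end{lemma}

\textbf{Proof of Lemma \ref{far}.} The map $f$ is bi-Lipschitz. So for almost
every $x$ no point $x_k$ is a break point, and $\psi$ and $f$ are differentiable
at all $x_k$. For such an $x$ put
$$
Y_k=\frac{\psi(x_k)}{\psi(x)}\,Df^k(x)>0 .
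$$
Differentiating (\ref{inv}) with the help of (\ref{der}), we find
\begin{align*}
\frac{Y_{k+1}-Y_k\cos\delta_k}{\sin\delta_k}&=\frac{\psi'+\rho}{\psi}(x_k)\,Y_k,\\
\frac{Y_k\cos\delta_{k-1}-Y_{k-1}}{\sin\delta_{k-1}}&=\frac{\psi'-\rho}{\psi}(x_k)\,Y_k .
\end{align*}
Let $Y$ be the continuous function on $\R$ which satisfies $Y(s_k)=Y_k$ and
solves $Y''+Y=0$ between consecutive points $s_k$. It is positive, because
$0<\delta_k<\pi$. The two identities say that
\begin{equation}\label{logder}
\frac{Y'(s_k\pm0)}{Y(s_k)}=\frac{\psi'\pm\rho}{\psi}(x_k).
\end{equation}
Therefore $Y''+Y=Y\mu$ in the sense of distributions, where $\mu$ is the measure
with mass $2\rho(x_k)/\psi(x_k)$ at each $s_k$.

We have $\rho(x)+\rho(x+\pi)=w(x)+w''(x)$. Hence (\ref{del}) and (\ref{riem})
give
\begin{equation}\label{mu}
\mu(J)=\int_J\Big(1+\frac{W''}{W}\Big)\,ds+o(1)
\end{equation}
for intervals $J$ of bounded length. In particular, when $\min\psi$ is large,
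$\mu(J)\leq C$ for all intervals of length $1$, with $C$ depending only on $K$.

We claim that $u=Y'/Y$ satisfies $|u|\leq C_1:=\max\{2C,4\}$. Suppose that
$u(s_*)\leq-C_1$ at a point $s_*$ different from all $s_k$. On $[s_*,s_*+1]$ the
function $v(s)=u(s+0)-\mu((s_*,s])$ is continuous, and $v'=-1-u^2$. So
$v\leq-C_1$ there, and $u\leq v+C\leq v/2$. This gives $(1/v)'\geq1/4$, whence
$1/v(s_*+1)\geq-1/C_1+1/4\geq0$. That contradicts $v<0$. The case
$u(s_*)\geq C_1$ follows by reversing the direction of $s$.

Now take any sequence of invariant curves with $\min\psi\to\infty$, and for each
of them a point $x\in[0,2\pi)$ as above. We have $Y(s_0)=1$ and
$|Y'|\leq C_1Y$. So along a subsequence the numbers $s_0$ and $Y'(s_0+0)$
converge, and $Y$ converges locally uniformly to a function $Y_\infty\geq0$.
Integrating the equation $Y''=-Y+Y\mu$ and using (\ref{mu}), we see that $Y'$
also converges locally uniformly, and that
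$$
Y_\infty''=\frac{W''}{W}\,Y_\infty .
$$
The general solution of this equation is $W(s)\big(c_1+c_2\int_0^sW^{-2}\big)$.
It is nonnegative on the whole line only if $c_2=0$. Thus $Y_\infty$ is the
multiple of $W$ which equals $1$ at $\lim s_0$.

As the sequence was arbitrary, we conclude that
$$
Y'(s_0+0)=\frac{W'(s_0)}{W(s_0)}+o(1),\qquad Y_k=(1+o(1))\frac{w(x_k)}{w(x)} .
$$
By (\ref{logder}), the first relation is the first assertion of the lemma.
Integrating that assertion gives $\psi(x_k)/\psi(x)=(1+o(1))\,w(x)/w(x_k)$.
Together with the second relation, this proves the formula for $Df^k$. \qed

\medskip
\textbf{Proof of Theorem \ref{A}.} Let $\psi$ be an invariant curve and put
$\nu=\psi(0)w(0)$. By Lemma \ref{far} and (\ref{del}),
\begin{equation}\label{nu}
\psi=(1+o(1))\frac{\nu}{w},\qquad \delta_k=(1+o(1))\frac{w(x_k)^2}{\nu}.
\end{equation}
Let $L$ be the integer part of $\nu\int_0^{2\pi}w^{-2}dx$. By (\ref{nu}),
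$s_L-s_0$ is bounded by a constant depending only on $K$, and
$$
\sum_{k<L}\delta_k\,w(x_k)^{-2}=\int_0^{2\pi}w^{-2}dx+o(1).
$$
Here and below the sums start at $k=0$. Comparing with (\ref{riem}) for
$G=w^{-2}$, we get $s_L-s_0=2\pi+o(1)$ for every $x$.

Apply (\ref{riem}) again, this time to the piecewise continuous function
$G=(\rho w^3)'$. The integral of $G$ over $S^1$ and the jumps of $\rho w^3$ add
up to zero. Hence
\begin{equation}\label{total}
\sum_{k<L}\delta_k\,(\rho w^3)'(x_k)=-\sigma_K+o(1).
\end{equation}

Put $h=f^L$ and $\Sigma=\bigcup_{0\leq k<L}f^{-k}(B(K))$. Let $I=[x,x+\ell]$ be
an arc whose interior misses $\Sigma$. Then the arcs $I_k=f^k(I)$, $0\leq k<L$,
have no break points in their interiors. From now on $o(1)$ denotes a quantity
which is uniformly as small as we wish when $\min\psi$ is large enough and
$\ell$ is small enough, the bound on $\ell$ depending on the curve.

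Integrating (\ref{slope}), we find that
$|I_k|=(1+o(1))\,\ell\,w(x_k)^2/w(x)^2$, and that the mean of $\psi'$ over $I_k$
equals $\psi(x_k)\big(-w'(x_k)/w(x_k)+o(1)\big)$. Lemma \ref{step} and
(\ref{nu}) now give
\begin{align*}
A(I_{k+1})-A(I_k)
&=-\frac{|I_k|^3\,\psi(x_k)}{6\,w(x_k)^3}\Big((\rho w^3)'(x_k)+o(1)\Big)\\
&=-\frac{\nu^2\ell^3}{6\,w(x)^6}\,\delta_k\Big((\rho w^3)'(x_k)+o(1)\Big).
\end{align*}
We sum over $0\leq k<L$. Since $\sum_{k<L}\delta_k$ is bounded, (\ref{total})
yields
$$
A(h(I))-A(I)=\frac{\nu^2\ell^3}{6\,w(x)^6}\,\big(\sigma_K+o(1)\big).
$$

Since $\sigma_K\neq0$, there is $R_0$ with the following property. If
$\min\psi\geq R_0$, then the last error term is less than $|\sigma_K|/2$ in
modulus for all sufficiently small $\ell$. For such a curve (\ref{drift}) holds
with the sign of $\sigma_K$ and with $c=\nu^2|\sigma_K|/(12\|w\|^6)$. This
contradicts Theorem \ref{core} and proves assertion (1). Assertion (2) follows
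from Theorem \ref{esc}. \qed

\section{Proof of Theorem \ref{B}}

For a positive integer $R$ let $\mathcal G_R$ be the set of those
$p\in\mathcal O$ which have no invariant curve with values in $[1/R,R]$. By
Lemma \ref{closed} this set is open.

\begin{lemma}\label{dense}
The set $\mathcal G_R$ is dense in $\mathcal O$.
\end{lemma}

\textbf{Proof of Lemma \ref{dense}.} It is enough to approximate a function
$p\in\mathcal O$ of class $C^\infty$. Put $\rho=p+p''$. Call a table with
support function $\tilde p$ and radius of curvature $\tilde\rho$ \emph{nearby}
if
$$
\|\tilde p-p\|_{C^1}+\|\tilde\rho-\rho\|\leq\varepsilon_0 .
$$
For small $\varepsilon_0>0$, Lemma \ref{lip} gives one Lipschitz constant
$\Lambda$ for all invariant curves with values in $[1/R,R]$ of all nearby
tables. Fix such an $\varepsilon_0$ and put
$$
M=\|\rho'\|+R\big(3\Lambda(\|\rho\|+\varepsilon_0)+1\big).
$$

Let $\chi$ be the $2\pi$-periodic function with $\chi(x)=x$ on $[-\pi,\pi)$. For
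$m\geq2$ the function $\chi(mx)$ has no harmonics of order one. So the equation
$$
q_m+q_m''=\frac Mm\,\chi(mx)
$$
has a periodic solution, given by a Fourier series. From this series and the
equation we get $\|q_m\|_{C^1}+\|q_m''\|=O(1/m)$. For large $m$, therefore,
$p_m=p+q_m$ is the support function of a nearby $P$-table, whose radius of
curvature $\rho_m$ is bounded away from $0$. Off the break points,
$\rho_m'=\rho'+M$.

Suppose that $p_m$ has an invariant curve $\psi$ with values in $[1/R,R]$. By
the choice of $M$,
$$
\psi(x)\rho_m'(x)-3\rho_m(x)\frac{\psi(x+\ell)-\psi(x)}{\ell}\geq1
$$
for all $x$ and $\ell>0$. Lemma \ref{step} then gives
$A(f(I))-A(I)\leq-|I|^3/12$ for all short arcs with no break point in their
interiors. This contradicts Theorem \ref{core}. So $p_m$ has no such curve.

Let $p_{m,\varepsilon}$ be the convolution of $p_m$ with a smooth nonnegative
approximate identity of width $\varepsilon$. Its radius of curvature lies
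between $\inf\rho_m$ and $\sup\rho_m$, so $p_{m,\varepsilon}\in\mathcal O$.
Moreover $p_{m,\varepsilon}\to p_m$ in $C^1$ as $\varepsilon\to0$. By Lemma
\ref{closed}, $p_{m,\varepsilon}\in\mathcal G_R$ for all small $\varepsilon$.
Finally,
$$
\limsup_{\varepsilon\to0}\|p_{m,\varepsilon}-p\|_{C^2}=O(1/m).
$$
Taking $m$ large and then $\varepsilon$ small proves the lemma. \qed

\medskip
\textbf{Proof of Theorem \ref{B}.} The set $\mathcal O$ is open in a Banach
space. By Lemma \ref{dense} and Baire's theorem, $\bigcap_R\mathcal G_R$ is a
dense $G_\delta$ subset of $\mathcal O$. Every invariant curve takes its values
in some interval $[1/R,R]$, so the tables of this subset have no invariant
curves. Theorem \ref{esc} now gives the required orbit for every $R>0$. \qed

\begin{thebibliography}{99}

\bibitem{Bo} P.~Boyland, Dual billiards, twist maps and impact oscillators,
\emph{Nonlinearity} 9 (1996), 1411--1438.

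\bibitem{Bu} S.~Bullett, Invariant circles for the piecewise linear standard
map, \emph{Comm. Math. Phys.} 107 (1986), 241--262.

\bibitem{DF} D.~Dolgopyat and B.~Fayad, Unbounded orbits for semicircular outer
billiard, \emph{Ann. Henri Poincar\'e} 10 (2009), 357--375.

\bibitem{Do} R.~Douady, \emph{Applications du th\'eor\`eme des tores
invariants}, Th\`ese de troisi\`eme cycle, Universit\'e Paris VII, 1982.

\bibitem{DMS} A.~Dzhalilov, D.~Mayer and U.~Safarov, Conjugacies between
$P$-homeomorphisms with several breaks, arXiv:1408.5732 (2014).

\bibitem{GS} E.~Gutkin and N.~Sim\'anyi, Dual polygonal billiards and necklace
dynamics, \emph{Comm. Math. Phys.} 143 (1992), 431--449.

\bibitem{He} M.~Herman, \emph{Sur les courbes invariantes par les
diff\'eomorphismes de l'anneau}, Vol.~1, Ast\'erisque 103--104, 1983.

\bibitem{Ho} E.~Hopf, Closed surfaces without conjugate points, \emph{Proc. Nat.
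Acad. Sci. USA} 34 (1948), 47--51.

\bibitem{Hu} A.~Hubacher, Instability of the boundary in the billiard ball
problem, \emph{Comm. Math. Phys.} 108 (1987), 483--488.

\bibitem{KO} Y.~Katznelson and D.~Ornstein, Twist maps and Aubry--Mather sets,
\emph{Contemp. Math.} 211 (1997), 343--357.

\bibitem{Ko} R.~Ko{\l}odziej, The antibilliard outside a polygon, \emph{Bull.
Polish Acad. Sci. Math.} 37 (1989), 163--168.

\bibitem{LC} P.~Le Calvez, Propri\'et\'es dynamiques des r\'egions
d'instabilit\'e, \emph{Ann. Sci. \'Ecole Norm. Sup.} 20 (1987), 443--464.

\bibitem{Ma} J.~Mather, Variational construction of orbits of twist
diffeomorphisms, \emph{J. Amer. Math. Soc.} 4 (1991), 207--263.

\bibitem{Mo1} J.~Moser, \emph{Stable and Random Motions in Dynamical Systems},
Ann. of Math. Studies 77, Princeton University Press, 1973.

\bibitem{Mo2} J.~Moser, Is the solar system stable?, \emph{Math. Intelligencer}
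1 (1978), 65--71.

\bibitem{Ne} B.~H.~Neumann, Sharing ham and eggs, \emph{Iota}, Manchester
University, 1959.

\bibitem{vN} J.~von Neumann, Zur Operatorenmethode in der klassischen Mechanik,
\emph{Ann. of Math.} 33 (1932), 587--642.

\bibitem{S1} R.~E.~Schwartz, Unbounded orbits for outer billiards I, \emph{J.
Mod. Dyn.} 1 (2007), 371--424.

\bibitem{S2} R.~E.~Schwartz, \emph{Outer Billiards on Kites}, Ann. of Math.
Studies 171, Princeton University Press, 2009.

\bibitem{Ta} F.~Takens, A $C^1$ counterexample to Moser's twist theorem,
\emph{Indag. Math.} 33 (1971), 378--386.

\bibitem{VS} F.~Vivaldi and A.~Shaidenko, Global stability of a class of
discontinuous dual billiards, \emph{Comm. Math. Phys.} 110 (1987), 625--640.

\end{thebibliography}

\end{document}
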